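\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{variant}[equation]{Variant}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\Innbar}{\overline{\Inn}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\FF}{\mathbb{F}}
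\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}

\title{Approximately inner automorphism groups made discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an analogue of the Mather--Thurston theorem for every separable, stable, $\OO_\infty$-stable $C^*$-algebra, without assuming simplicity or nuclearity: the group of approximately inner automorphisms, made discrete, has the homology of its topological classifying space. With finite coefficients we obtain the same conclusion for a class of stably finite algebras, which includes the stabilized Jiang--Su algebra and the stable simple non-elementary AF algebras.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a topological group and let $G^\delta$ be the underlying discrete group. The map $BG^\delta\to BG$ compares flat $G$-bundles with arbitrary ones, and it is a basic problem to decide when it induces an isomorphism in homology. By the theorem of Mather and Thurston \cite{Mat,Thu,McD}, it does so for the homeomorphism group of a closed manifold. For Lie groups it fails to do so integrally, and Milnor \cite{Mil} conjectured that it does with finite coefficients. For linear groups over operator algebras the problem is the subject of the acyclicity theorems of de la Harpe and McDuff \cite{HM} and, stably, of the comparison between algebraic and topological K-theory \cite{SW,CP}.

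The noncommutative counterpart of a homeomorphism group is the automorphism group of a $C^*$-algebra $A$. Its homotopy type is known in important cases \cite{Dad,DP}. When $A$ is simple, nuclear and purely infinite, flat bundles over the classifying space of a torsion-free amenable group are understood as well \cite{Mey,GS}. The results in the literature known to us on the group structure itself concern mostly normal subgroups \cite{ER,NR,Out}. In this paper we solve the comparison problem for the group $\Innbar(A)$ of approximately inner automorphisms of an arbitrary separable algebra with $A\cong A\otimes\OO_\infty\otimes\KK$: the map $B\Innbar(A)^\delta\to B\Innbar(A)$ is acyclic. If $A$ only absorbs the Jiang--Su algebra $\ZZ$, we prove the analogue of Milnor's conjecture, under a hypothesis on continuous families of automorphisms. If $A$ absorbs $\OO_2$, we show that $\Innbar(A)$ is an acyclic group. The precise statement is Theorem \ref{thm:main}.

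The proof uses no classification theory. Its main step is a homological form of Elliott's intertwining argument \cite{Ell}, in which the usual uniqueness theorem is replaced by the acyclicity of a group of central sequences. Combined with classification, the theorem applies to the ideal preserving automorphisms of a nuclear algebra with any ideal lattice (Example \ref{ex:nuclear}). It also shows that for a nuclear, stable, $\OO_2$-stable algebra, $\Aut(A)$ has the homology of the homeomorphism group of the primitive ideal space (Example \ref{ex:prim}). In the stably finite case it gives Milnor's conjecture for the groups $\Aut(D\otimes\KK)$ of Dadarlat--Pennig theory (Example \ref{ex:ssa}) and for simple AF algebras (Example \ref{ex:af}).

Section \ref{sec:groups} collects some facts about group homology, and Section \ref{sec:mult} treats unitary groups of multiplier algebras. The intertwining argument is given in Section \ref{sec:crossed}, for an arbitrary crossed module of Polish groups. We verify its hypothesis on central sequences in Section \ref{sec:central} and prove the main theorem in Section \ref{sec:main}. The applications are in Section \ref{sec:ex}.

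\section{Discrete and topological groups}\label{sec:groups}
This section contains standard material. The homology of a group always means the homology of the underlying discrete group, with coefficients in a field $\Bbbk$ unless stated otherwise. A group or space is \emph{$\Bbbk$-acyclic} if its reduced homology vanishes, and \emph{acyclic} if this holds for every $\Bbbk$. A surjection of groups with $\Bbbk$-acyclic kernel is a homology isomorphism. In particular, any two of its sections induce the same isomorphism. Homology commutes with directed colimits of groups.

A class $x\in H_q(\Lambda)$ with $q>0$ is \emph{primitive} if the diagonal sends it to $x\times1+1\times x$. If $x$ is primitive and $\varphi,\psi\colon\Lambda\to H$ have commuting images, then their pointwise product satisfies
\begin{equation}\label{eq:add}
(\varphi\psi)_*x=\varphi_*x+\psi_*x .
\end{equation}
The next lemma is the mechanism behind the usual acyclicity arguments by infinite repetition, cf.\ \cite{Mat,Var}.

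\begin{lemma}\label{lem:prim}
Let $H$ be a group. If every primitive class of every finitely generated subgroup $\Lambda\subseteq H$ maps to zero in $H_*(H)$, then $H$ is $\Bbbk$-acyclic.
\end{lemma}
\begin{proof}
A nonzero class of least positive degree in $H_*(H)$ is primitive, by the K\"unneth formula. The class and the equation expressing its primitivity are both defined over a finitely generated subgroup.
\end{proof}

For a topological group $G$ we take $BG$ to be the classifying space of the simplicial group $C(\Delta^\bullet,G)$, and we write $\overline BG$ for the homotopy fibre of $BG^\delta\to BG$. It depends only on the path component of the identity in $G$. If $\overline BG$ is $\Bbbk$-acyclic, then $BG^\delta\to BG$ is a homology isomorphism for all local systems of $\Bbbk$-vector spaces on $BG$.

\begin{lemma}\label{lem:simplicial}
Let $H$ be the identity path component of $G$. If the inclusion of constants $H\to C(\Delta^n,H)$ is a homology isomorphism for each $n$, then $\overline BG$ is $\Bbbk$-acyclic.
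\end{lemma}
\begin{proof}
The space $BH$ is the homotopy colimit of $[n]\mapsto B\big(C(\Delta^n,H)^\delta\big)$. By hypothesis the simplex category acts on this diagram by homology equivalences, and this category is contractible. Hence $BH^\delta\to BH$ is a homology equivalence, by the homological form of Quillen's Theorem B (\cite{MS}, \cite[Theorem 5.1]{MN}). Since $BH$ is simply connected, the Serre spectral sequence shows that the homotopy fibre is $\Bbbk$-acyclic.
\end{proof}

\section{Unitary groups of multiplier algebras}\label{sec:mult}
Throughout this section $A$ is a separable stable $C^*$-algebra, with multiplier algebra $\MM(A)$.

\begin{proposition}\label{prop:mult}
The unitary group $\UU(\MM(A))$ is acyclic.
\end{proposition}

For $A=\KK$ this is due to de la Harpe and McDuff \cite{HM}. Their proof uses exactly orthogonal subspaces, which are not available in a Hilbert module. We use almost orthogonal ones, constructed as in \cite{CH}, and keep track of Gram matrices in the manner of Sah \cite{Sah}.

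Choose isometries $s_n\in\MM(A)$ with $\sum_n s_ns_n^*=1$ strictly, and put
\[
\rho(x)=\sum_n s_nxs_n^*,\qquad S=\sum_n s_{n+1}s_n^* .
\]
Then $\rho(x)=s_1xs_1^*+S\rho(x)S^*$.

\begin{lemma}\label{lem:R}
Every countable subset of $\MM(A)$ lies in a unital $C^*$-subalgebra $R$ such that $s_1,S\in R$ and $\rho(R)\subseteq R$, and which contains projections $p_1\geq p_2\geq\cdots$ and isometries $t_j$ with the following properties:
\begin{enumerate}
\item $1\precsim p_j-p_{j+1}$ in $R$ for each $j$;
\item $\|t_j^*ap_j\|\to0$ for each $a\in R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose positive $f_k\in A$ with $\sum f_k^2=1$ strictly. For integers $m_1<n_1<m_2<n_2<\cdots$, the strict sums $r=\sum s_{m_k}f_k$ and $t=\sum s_{n_l}f_l$ are isometries with $r^*t=0$. Let $\varepsilon>0$ and finitely many $b\in\MM(A)$ be given. Since $s_n^*a\to0$ for $a\in A$, the integers can be chosen successively so that $\|f_ls_{n_l}^*bs_{m_k}f_k\|<\varepsilon2^{-k-l}$ for all $k,l$. Then $\|t^*br\|\leq\varepsilon$.

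We now construct isometries $r_j$ and $t_j$, starting from $r_0=1$. At the same time we enumerate, as $a_1,a_2,\dots$, the $\rho$-invariant $*$-algebra over $\mathbb Q[i]$ generated by the given set, by $1,s_1,S$ and by all the isometries constructed. At step $j$, choose $r$ and $t$ as above with $\|t^*a_lr_{j-1}r\|\leq1/j$ for $l\leq j$. Put $r_j=r_{j-1}r$, $t_j=t$ and $p_j=r_jr_j^*$. The isometry $r_{j-1}t_j$ has range under $p_{j-1}-p_j$. Let $R$ be the closure of $\{a_l\}$.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{prop:mult})]
It suffices to show that $\UU(R)$ is acyclic, for $R$ as in the lemma. Say that two isometries $a,a'\in R$ have the same \emph{germ} if $ap_j=a'p_j$ for large $j$. Let $W_n$ be the set of tuples of germs $\sigma=(a_0,\dots,a_n)$ whose Gram matrix
\[
\gamma_j(\sigma)=(p_ja_k^*a_lp_j)_{k,l}\in M_{n+1}(p_jRp_j)
\]
is invertible for some $j$. It is then invertible for all larger $j$, with the same lower bound. These sets form a semi-simplicial set $W$, on which $\UU(R)$ acts by left multiplication. By (2), given finitely many simplices $\sigma$, the tuples $(t_j,\sigma)$ are simplices for large $j$. So $W$ is acyclic. By the spectral sequence of the action, it remains to show that the orbit complex and all stabilizers are acyclic.

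For a simplex $\sigma$ and large $j$, the module $\sum_k a_kp_jR$ is isomorphic to $(p_jR)^{n+1}$ and has the form $(1-e_j)R$ for a projection $e_j$. The $e_j$ increase. Since $(e_{j+1}-e_j)R\cong((p_j-p_{j+1})R)^{n+1}$, property (1) gives $1\precsim e_{j+1}-e_j$.

Suppose that $\sigma$ and $\sigma'$ have the same Gram matrix $\gamma_j$. Then $a_kp_j\mapsto a'_kp_j$ defines a partial isometry from $1-e_j$ to $1-e'_j$, which carries $1-e_{j+1}$ to $1-e'_{j+1}$. Hence for some projection $r$ we have
\[
e'_{j+1}-e'_j\sim e_{j+1}-e_j\sim(1-e_j)\oplus r\sim(1-e'_j)\oplus r .
\]
It follows that $e_{j+1}\sim1\oplus r\sim e'_{j+1}$, so that some unitary carries $\sigma$ to $\sigma'$. Thus the orbits are classified by the germs of Gram matrices. Prefixing to $\sigma$ an isometry with range under some $e_j$ replaces $\gamma$ by $1\oplus\gamma$. This operation is a contraction of the orbit complex.

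Finally, the stabilizer of $\sigma$ consists of the unitaries $h$ with $h(1-e_j)=1-e_j$ for some $j$. Let $\Lambda$ be a finitely generated subgroup, so that one $j$ works for all $h\in\Lambda$. Choose isometries $v$ and $v'$ with ranges under $e_{j+1}-e_j$ and $e_{j+2}-e_{j+1}$. Put
\[
\psi(h)=v\rho(h)v^*+1-vv^*,\qquad\chi(h)=h\psi(h),\qquad y=vs_1e_j+vSv^* .
\]
Then $\psi(\Lambda)$ commutes with $\Lambda$, the element $y$ is a partial isometry with $y^*y=e_j+vv^*$, and $\psi(h)-1=y(\chi(h)-1)y^*$. Each of the partial isometries $v'y^*y$ and $v'y^*$ has orthogonal source and range, so it extends to a self-adjoint unitary in the stabilizer. These unitaries conjugate $\chi$ and $\psi$, respectively, to $1+v'(\chi-1)v'^*$. For a primitive class $x$, equation \eqref{eq:add} now gives $x+\psi_*x=\psi_*x$ in the homology of the stabilizer, and Lemma \ref{lem:prim} applies.
\end{proof}

\section{Crossed modules of Polish groups}\label{sec:crossed}
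A \emph{Polish crossed module} consists of a continuous homomorphism $\partial\colon U\to G$ of Polish groups and a jointly continuous action of $G$ on $U$ by automorphisms, such that
\[
\partial(g(u))=g\,\partial(u)\,g^{-1},\qquad\partial(u)(v)=uvu^{-1}.
\]
The basic example is $\Ad\colon\UU(\MM(A))\to\Innbar(A)$ for separable $A$, with the strict and the point-norm topology.

Let $\mathfrak u$ be a free ultrafilter on a countable set. The group $V_{\mathfrak u}$ of \emph{central sequences} is the group of families $(u_i)$ in $U$ with $\lim_{\mathfrak u}\partial u_i=1$, modulo the \emph{null} families, i.e.\ those with $\lim_{\mathfrak u}u_i=1$. The null families form a normal subgroup because the action is jointly continuous. The group $G$ acts on $V_{\mathfrak u}$.

\begin{proposition}\label{prop:intertwine}
Let $\partial\colon U\to G$ be a Polish crossed module with dense image. If $U$ and all the groups $V_{\mathfrak u}$ are $\Bbbk$-acyclic, then $G$ is $\Bbbk$-acyclic.
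\end{proposition}

We need some terminology for the proof. A \emph{twisted action} of a countable group $\Gamma$ is a pair $\xi=(\delta,f)$ of maps $\delta\colon\Gamma\to G$ and $f\colon\Gamma\times\Gamma\to U$ with $\delta_1=1$, $f_{1,g}=f_{g,1}=1$ and
\[
\delta_g\delta_h=\partial(f_{g,h})\delta_{gh},\qquad f_{g,h}f_{gh,k}=\delta_g(f_{h,k})f_{g,hk}.
\]
The twisted actions form a closed subset of $G^\Gamma\times U^{\Gamma\times\Gamma}$, on which we fix a complete metric $d$. The group $U^\Gamma$ of functions $x\colon\Gamma\to U$ with $x_1=1$ acts on this space by the homeomorphisms
\[
x\cdot(\delta,f)=\big(\partial(x_g)\delta_g,\ x_g\delta_g(x_h)f_{g,h}x_{gh}^{-1}\big).
\]

A twisted action $\xi$ defines an extension $E_\xi=U\times\Gamma$ of $\Gamma$ by $U$, with product $(v,g)(v',h)=(v\delta_g(v')f_{g,h},gh)$. It also defines a homomorphism $E_\xi\to G$, $(v,g)\mapsto\partial(v)\delta_g$. If $U$ is $\Bbbk$-acyclic, we obtain a map
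\[
\xi_*\colon H_*(\Gamma)\cong H_*(E_\xi)\longrightarrow H_*(G).
\]
This map is natural in $\Gamma$. For a homomorphism $\alpha\colon\Gamma\to G$ we have $(\alpha,1)_*=\alpha_*$. Moreover $(x\cdot\xi)_*=\xi_*$, because $(v,g)\mapsto(vx_g,g)$ is an isomorphism $E_{x\cdot\xi}\to E_\xi$ over both $\Gamma$ and $G$.

Let $\xi=(\alpha,1)$ and let $x^{(i)}\in U^\Gamma$. Directly from the definitions,
\begin{equation}\label{eq:crit}
\lim\nolimits_{\mathfrak u}x^{(i)}\cdot\xi=\xi\iff g\mapsto\big((x^{(i)}_g)_i,g\big)\text{ is a homomorphism }\Gamma\to V_{\mathfrak u}\rtimes_\alpha\Gamma .
\end{equation}

\begin{proof}[Proof (of Proposition \ref{prop:intertwine})]
Fix a free ultrafilter $\omega$ on $\NN$ and a class in $H_q(G)$ with $q>0$.

\emph{Step 1: lifting the class.} Consider the triples $(g,(u_n),(w_n))$ with $g\in G$, $\lim_\omega\partial u_n=g$ and $\lim_\omega\partial(w_n)g=1$. They form a group under
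\[
(g,u,w)(g',u',w')=(gg',\,uu',\,w\,g(w')).
\]
The triples with $g=1$ and with $u,w$ null form a normal subgroup, again by joint continuity. The quotient maps onto $G$ since $\partial$ has dense image, and the kernel $V_\omega\times V_\omega$ is $\Bbbk$-acyclic. So our class is $\alpha_*y$, where $\Gamma$ is a countable subgroup of the quotient, $\alpha\colon\Gamma\to G$ is the projection and $y\in H_q(\Gamma)$. Put $\xi=(\alpha,1)$ and $\eta=(1,1)$. Choosing representatives gives $u^{(n)},w^{(n)}\in U^\Gamma$ with
\[
\lim\nolimits_\omega u^{(n)}\cdot\eta=\xi,\qquad\lim\nolimits_\omega w^{(n)}\cdot\xi=\eta .
\]

\emph{Step 2: the two composites.} Let $\mathfrak u$ be the ultrafilter on $\NN\times\NN$ consisting of the sets $T$ with $\{m:\{n:(m,n)\in T\}\in\omega\}\in\omega$. Taking the limit first in $n$ and then in $m$ gives
\[
\lim\nolimits_{\mathfrak u}u^{(m)}w^{(n)}\cdot\xi=\xi,\qquad\lim\nolimits_{\mathfrak u}w^{(m)}u^{(n)}\cdot\eta=\eta .
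\]
Embed $\Gamma$ in the group $\Sigma$ of all permutations of $\NN$, which is acyclic \cite{HM}. By \eqref{eq:crit}, the projection $(V_{\mathfrak u}\rtimes_\alpha\Gamma)\times\Sigma\to\Gamma$ has the two sections
\[
\sigma_0(g)=(1,g,1),\qquad\sigma_1(g)=\big((u^{(m)}_gw^{(n)}_g)_{m,n},\,g,\,g\big).
\]
The factor $\Sigma$ only serves to make their images intersect trivially. The kernel of the projection is $\Bbbk$-acyclic, so $\sigma_{0*}y=\sigma_{1*}y$. This equation already holds in a countable subgroup $\Lambda$ containing both images. Let $\xi_\Lambda$ be the pullback of $\xi$ along $\Lambda\to\Gamma$. Choose representatives $z^{(m,n)}\in U^\Lambda$ for the $V_{\mathfrak u}$-coordinates such that
\[
z^{(m,n)}\circ\sigma_0=1,\qquad z^{(m,n)}\circ\sigma_1=u^{(m)}w^{(n)}.
\]
By \eqref{eq:crit} again, $\lim_{\mathfrak u}z^{(m,n)}\cdot\xi_\Lambda=\xi_\Lambda$.

The same construction for $\eta$ gives a countable group $\Lambda'$, homomorphisms $\sigma'_0,\sigma'_1\colon\Gamma\to\Lambda'$ with $\sigma'_{0*}y=\sigma'_{1*}y$, and functions $z'^{(m,n)}\in U^{\Lambda'}$. These restrict to $1$ along $\sigma'_0$ and to $w^{(m)}u^{(n)}$ along $\sigma'_1$, and $\lim_{\mathfrak u}z'^{(m,n)}\cdot\eta_{\Lambda'}=\eta_{\Lambda'}$.

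\emph{Step 3: intertwining.} For integers $n_1<n_2<\cdots$ put $P_0=1$, $P'_0=1$ and
\[
P_k=P_{k-1}\,z^{(n_{2k-1},n_{2k})},\qquad P'_k=P'_{k-1}\,z'^{(n_{2k},n_{2k+1})},
\]
\[
x_k=P_k\circ\sigma_1=u^{(n_1)}w^{(n_2)}\cdots u^{(n_{2k-1})}w^{(n_{2k})}.
\]
We choose the integers so that each of the three distances
\[
d(P_k\xi_\Lambda,P_{k-1}\xi_\Lambda),\qquad d(P'_k\eta_{\Lambda'},P'_{k-1}\eta_{\Lambda'}),\qquad d(x_ku^{(n_{2k+1})}\eta,\,x_k\xi)
\]
is less than $2^{-k}$. Once the earlier integers are fixed, continuity shows that the first condition holds for a set of pairs $(n_{2k-1},n_{2k})$ in $\mathfrak u$. Likewise the second holds for a set of pairs $(n_{2k},n_{2k+1})$ in $\mathfrak u$, and the third for a set of integers $n_{2k+1}$ in $\omega$. By the definition of $\mathfrak u$, it is therefore enough to take each $n_j$ in finitely many members of $\omega$ determined by its predecessors.

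The limits $\zeta=\lim P_k\xi_\Lambda$ and $\zeta'=\lim P'_k\eta_{\Lambda'}$ now exist. We have $\sigma_0^*\zeta=\xi$ and $\sigma_0'^*\zeta'=\eta$. Since $u^{(n_1)}(P'_k\circ\sigma'_1)=x_ku^{(n_{2k+1})}$, the third condition gives
\[
\sigma_1^*\zeta=\lim x_k\xi=u^{(n_1)}\cdot\sigma_1'^*\zeta' .
\]
Consequently
\[
\alpha_*y=\zeta_*\sigma_{0*}y=\zeta_*\sigma_{1*}y=\zeta'_*\sigma'_{1*}y=\zeta'_*\sigma'_{0*}y=\eta_*y=0.\qedhere
\]
\end{proof}

\section{Central sequences}\label{sec:central}
Let $A$ be a separable $C^*$-algebra with a strictly positive element $b$. We realize a simplex $X$ as the set of $t\in\mathbb R^n_{\geq0}$ with $|t|=\sum t_j\leq1$, and write $A_X=C(X)\otimes A$. The multipliers of $A_X$ are the bounded, strictly continuous functions $X\to\MM(A)$. Fix a free ultrafilter on a countable set, which we identify with $\NN$. All limits in $i$ are taken along it.

For a sequence $D_\bullet$ of unital nuclear $C^*$-algebras, consider the sequences of unitaries $u_i\in\MM(A_X\otimes D_i)$ such that
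\begin{equation}\label{eq:V}
u_i(0)=1,\qquad\|[u_i,a\otimes1]\|\to0\quad\text{for all }a\in A.
\end{equation}
Let $V(D_\bullet)$ be the group of these sequences, modulo those with $\|(u_i-1)(b\otimes1)\|\to0$. It is functorial for unital homomorphisms $D_i\to D'_i$. We write $V(D)$ when the sequence is constant, and $V=V(\mathbb C)$.

\begin{proposition}\label{prop:V}
If $A\cong A\otimes\OO_\infty$, then $V$ is acyclic. If $A\cong A\otimes\ZZ$, then $V$ is $\FF_\ell$-acyclic for every prime $\ell$.
\end{proposition}

Whenever a countable subgroup $\Lambda$ of one of these groups is given, we choose representatives $z_i(\lambda)$ and increasing finite sets $\Lambda_i$ with union $\Lambda$. Estimates of size $1/i$, valid for $\lambda\in\Lambda_i$, then become identities on $\Lambda$.

A positive contraction $h\in D$ defines a unital homomorphism $C(X)\to C(X)\otimes D$, sending $f$ to the function $t\mapsto f(ht)$ given by functional calculus. Tensor it with $A$ and extend it to multipliers. In this way a sequence $h=(h_i)$ of positive contractions $h_i\in D_i$ gives a homomorphism
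\[
\varphi_h\colon V\longrightarrow V(D_\bullet),\qquad\varphi_h(z)_i(t)=z_i(h_it).
\]
For example, $\varphi_1(z)=z\otimes1$. If $h_ih'_i=0$ for all $i$, then $\varphi_h$ and $\varphi_{h'}$ have commuting images and $\varphi_h\varphi_{h'}=\varphi_{h+h'}$, because $z_i(0)=1$.

\begin{lemma}\label{lem:conj}
Suppose that for each $i$, the element $h'_i$ is a norm limit of conjugates of $h_i$ by unitaries connected to $1$. Then $\varphi_h$ and $\varphi_{h'}$ are conjugate on every countable subgroup $\Lambda\subseteq V$.
\end{lemma}
\begin{proof}
The element $z_i(\lambda)(h_it)(b\otimes1)$ of $A_X\otimes D_i$ depends continuously on $h_i$, by polynomial approximation. We may therefore assume that $h'_i=v_ih_iv_i^*$. Choose $N_i$ with $\|(z_i(\lambda)(t)-1)b\|\leq1/i$ for $|t|\leq1/N_i$ and $\lambda\in\Lambda_i$, and choose a unitary path $\gamma_i$ from $1$ to $v_i$. The functions $t\mapsto1\otimes\gamma_i(\min(1,N_i|t|))$ define an element of $V(D_\bullet)$ which conjugates $\varphi_h$ to $\varphi_{h'}$ on $\Lambda$.
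\end{proof}

Let $E_n$ be the unitization of $C_0(0,1]\otimes M_n$, and let $\tau$ be the coordinate function on $[0,1]$. The next lemma says that $\varphi_1$ does not change in homology if we alter it on a sufficiently small part of $D_i$.

\begin{lemma}\label{lem:small}
For each $x\in H_*(V)$ there is a sequence $(n_i)$ with the following property. If $\pi_i\colon E_{n_i}\to D_i$ are unital homomorphisms and $h_i=1-\pi_i(\tau e_{11})$, then $(\varphi_h)_*x=(\varphi_1)_*x$.
\end{lemma}
\begin{proof}
Let $\widehat V$ be the directed colimit of the groups $V(E_{n_\bullet})$ over all sequences $(n_i)$, formed using the upper left corner inclusions. Evaluation at $\tau=0$ gives a map $\widehat V\to V$, of which $\varphi_1$ and $\varphi_{1-\tau e_{11}}$ are both sections. We will show that its kernel $P$ is acyclic. The two sections then agree on $x$ in some $V(E_{n_\bullet})$, and the lemma follows by applying the $\pi_i$.

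A finitely generated subgroup $\Lambda\subseteq P$ is represented by strictly continuous functions
\[
z_i(\lambda)\colon X\times[0,1]\longrightarrow\UU\big(M_{n_i}(\MM(A))\big)
\]
which equal $1$ when $t=0$ or $\tau=0$. The transition maps of the colimit are given on these by $z\mapsto z\oplus1$. Choose $N=N_i$ so that for $\lambda\in\Lambda_i$, the function $z_i(\lambda)(b\otimes1)$ varies by at most $1/i$ when $t$ and $\tau$ vary by at most $1/N$ each. Define $\psi\colon\Lambda\to P$ by
\[
\psi(\lambda)_i(t,\tau)=1_{n_i}\oplus\bigoplus_{j=1}^{N}z_i(\lambda)\big((1-j/N)t,\tau\big).
\]
This is a homomorphism whose image commutes with $\Lambda$. By the choice of $N$, the product $\lambda\psi(\lambda)$ is represented by
\[
\bigoplus_{j=1}^{N}z_i(\lambda)\big((1-j/N)t,\tau\big)\oplus1_{n_i}.
\]
This is the conjugate of $\psi(\lambda)_i$ by a permutation matrix $v_i$. Let $\gamma_i$ be a path of unitary matrices from $1$ to $v_i$. The functions $\gamma_i(\min(1,N|t|,N\tau))$ define an element of $P$. They equal $v_i$ except on a set where $\|(\psi(\lambda)_i-1)(b\otimes1)\|\leq1/i$ for $\lambda\in\Lambda_i$. Thus $\lambda\mapsto\lambda\psi(\lambda)$ is conjugate to $\psi$ in $P$. By \eqref{eq:add}, every primitive class of $\Lambda$ vanishes in $P$, and $P$ is acyclic by Lemma \ref{lem:prim}. This telescoping of a homotopy is modelled on an argument of Phillips \cite{Phi}.
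\end{proof}

If $A\cong A\otimes D$ and $D$ is one of $\OO_\infty$, $\ZZ$, $\OO_2$ or $M_{\ell^\infty}$, then $D\cong D^{\otimes\infty}$. Hence there are isomorphisms
\begin{equation}\label{eq:Theta}
\Theta_k\colon A\otimes D\longrightarrow A\qquad\text{with}\qquad\Theta_k(a\otimes1)\to a\quad(a\in A).
\end{equation}
Any sequence $k(i)\geq i$ gives a homomorphism $\Theta\colon V(D)\to V$, $(u_i)\mapsto(\Theta_{k(i)}(u_i))$. For each multiplier $z$ of $A_X$ we have $\Theta_k(z\otimes1)\to z$ strictly. So, for a given countable $\Lambda\subseteq V$, we can choose $k(i)$ such that $\Theta\varphi_1$ is the inclusion of $\Lambda$.

\begin{proof}[Proof (of Proposition \ref{prop:V})]
By Lemma \ref{lem:prim} and the preceding paragraph, it suffices to show that $(\varphi_1)_*x=0$ in $H_*(V(D))$ for every primitive class $x$ of a finitely generated subgroup of $V$. Let $(n_i)$ be as in Lemma \ref{lem:small}.

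Let $D=\OO_\infty$ and let $q\neq0,1$ be a projection in $D$. For every $n$ there is a homomorphism $M_n\to D$ sending $e_{11}$ to $q$. Using evaluation at $\tau=1$, it gives a unital homomorphism $E_n\to D$ sending $\tau e_{11}$ to $q$. Lemma \ref{lem:small} yields $(\varphi_{1-q})_*x=(\varphi_1)_*x$, and by symmetry $(\varphi_q)_*x=(\varphi_1)_*x$. Since $\varphi_1=\varphi_q\varphi_{1-q}$, equation \eqref{eq:add} shows that $(\varphi_1)_*x=0$.

Now let $D=\ZZ$ and $\Bbbk=\FF_\ell$. For every $m$, the algebra $\ZZ$ contains the dimension drop algebra $Z_{m,m+1}$ unitally \cite{JS}. The presentation of the latter (\cite[Proposition 5.1]{RW}, \cite[Proposition 2.1]{Sat}) provides a unital homomorphism $\Phi\colon E_m\to\ZZ$ and an element $y\in\ZZ$ with
\[
y^*y=1-\Phi(\tau1_m),\qquad\Phi(\tau e_{11})y=y .
\]
The contractions $y_j=\Phi(\tau e_{j1})y$, for $1\leq j\leq m$, satisfy $y_j^*y_l=\delta_{jl}\,y^*y$. They also satisfy $y_ly_j=0$, because $y^*yy_j=\Phi(\tau e_{j1})(1-\Phi(\tau1_m))y=0$. These are the defining relations of the cone over $M_{m+1}$ \cite{Lor}. We thus obtain a unital homomorphism $\pi\colon E_{m+1}\to\ZZ$ with $1-\pi(\tau e_{11})=\Phi(\tau1_m)$.

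For each $i$, apply this with a multiple $m\geq n_i$ of $\ell$, and put $h_i=\Phi(\tau1_m)$. Then $(\varphi_1)_*x=(\varphi_h)_*x$ by Lemma \ref{lem:small}. Write $1_m=q_1+\dots+q_\ell$ as a sum of projections of equal rank. The elements $\tau q_a\in E_m$ are mutually orthogonal. They are approximately conjugate by unitaries connected to $1$: use a rotation which is constant outside a short interval at $\tau=0$. By Lemma \ref{lem:conj}, the restriction of $\varphi_h$ to our subgroup is a product of $\ell$ commuting, mutually conjugate homomorphisms. Hence $(\varphi_h)_*x$ is a multiple of $\ell$, and vanishes.
\end{proof}

\begin{variant}\label{var:abs}
Let $V^{\mathrm{abs}}(D)$ and $V^{\mathrm{abs}}$ be defined as above, but with $X$ a point and without the condition $u_i(0)=1$. Then $V^{\mathrm{abs}}$ is acyclic if $A\cong A\otimes\OO_2$, and it is $\FF_\ell$-acyclic if $A\cong A\otimes M_{\ell^\infty}$.

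Indeed, for a projection $q\in D$ put $\varphi_q(z)=z\otimes q+1\otimes(1-q)$. Orthogonal projections give commuting homomorphisms, and unitarily equivalent projections give conjugate ones. In $M_{\ell^\infty}$ the unit is a sum of $\ell$ unitarily equivalent projections, so $(\varphi_1)_*x$ is a multiple of $\ell$ for primitive $x$. In $\OO_2$ all projections $q\neq0,1$ are unitarily equivalent, and the unit is a sum of two of them as well as of three. Hence $(\varphi_1)_*x=2(\varphi_q)_*x=3(\varphi_q)_*x$, which forces $(\varphi_1)_*x=0$. We conclude with $\Theta$ and Lemma \ref{lem:prim} as before.
\end{variant}

\section{The main theorem}\label{sec:main}
We give $\Aut(A)$ the point-norm topology, and write $\Innbar(A)$ for the closure of the group $\Inn(A)$ of automorphisms implemented by unitary multipliers. A continuous map $\alpha\colon X\to\Aut(A)$ on a simplex defines an automorphism of $A_X$. For a closed subgroup $G\subseteq\Aut(A)$ containing $\Inn(A)$, consider the following condition:
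\begin{itemize}
\item[$(*)$] for every simplex $X$, every continuous $\alpha\colon X\to G$ with $\alpha_0=\id$ is approximately inner as an automorphism of $A_X$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $A$ be a separable stable $C^*$-algebra.
\begin{enumerate}
\item[(a)] If $A\cong A\otimes\OO_\infty$, then $B\Innbar(A)^\delta\to B\Innbar(A)$ has acyclic homotopy fibre.
\item[(b)] If $A\cong A\otimes\ZZ$ and $G$ satisfies $(*)$, then the homotopy fibre of $BG^\delta\to BG$ is $\FF_\ell$-acyclic for every prime $\ell$.
\item[(c)] If $A\cong A\otimes\OO_2$, then the discrete group $\Innbar(A)$ is acyclic. If $A\cong A\otimes M_{\ell^\infty}$, it is $\FF_\ell$-acyclic.
\end{enumerate}
\end{theorem}

\begin{remark}
Parts (a) and (c) need no hypothesis of simplicity, exactness or nuclearity. Stability is used in an essential way, through Proposition \ref{prop:mult}, and we make no assertion about unital algebras. Nor do we make any assertion about rational homology in (b).
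\end{remark}

\begin{corollary}
Let $A$ be as in (a), and let $H$ be the identity path component of $\Innbar(A)$. Then $H$ is perfect and its Schur multiplier is isomorphic to $\pi_1(H)$. Every bundle with structure group $\Innbar(A)$ over a CW complex becomes flat after pullback along an acyclic map.
\end{corollary}
\begin{proof}
The space $BH$ is simply connected and has the integral homology of $BH^\delta$, so the first statement follows from the Hurewicz theorem. For the second, take the homotopy pullback of $B\Innbar(A)^\delta\to B\Innbar(A)$ along the classifying map.
\end{proof}

For the proof of (a), we first show that condition $(*)$ is automatic. The argument is a version of Phillips' proof that homotopy implies unitary equivalence in the limit \cite{Phi}.

\begin{lemma}\label{lem:families}
If $A$ is separable and $A\cong A\otimes\OO_\infty\otimes\KK$, then $\Innbar(A)$ satisfies $(*)$.
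\end{lemma}
\begin{proof}
Let $\beta\colon X\to\Innbar(A)$ be continuous, let $F\subseteq A_X$ be finite and let $\varepsilon>0$. There are a finite partition of unity $(f_l)$ on $X$ and unitaries $u_l\in\MM(A)$ such that $\|u_l\beta_t(a_t)-a_tu_l\|<\varepsilon/2$ for $a\in F$ and $t$ in the support of $f_l$. Let $S_l$ be distinct generators of $\OO_\infty$, and let $\Theta_k$ be as in \eqref{eq:Theta}. For large $k$,
\[
v=\sum\nolimits_l f_l^{1/2}\,\Theta_k(1\otimes S_l)\,u_l
\]
is an isometry in $\MM(A_X)$ with $\|v\beta(a)-av\|<\varepsilon$ for $a\in F$. Given finitely many maps $\beta$, we obtain such isometries with orthogonal ranges by using disjoint sets of generators.

Let $\mathcal F$ be Kirchberg's central sequence algebra of $A_X$ \cite{Kir06}. It consists of the bounded sequences in $\MM(A_X)$ which asymptotically commute with each element of $A_X$, modulo those which tend strictly to $0$. It is unital, and it contains $\OO_\infty$ unitally.

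Let $\alpha$ be as in $(*)$, and choose increasing self-adjoint finite sets $F_i\subseteq A_X$ with dense union. For each $i$, choose $N=N_i$ such that the maps $\alpha^{(j)}_t=\alpha_{jt/N}$, for $0\leq j\leq N$, satisfy $\|\alpha^{(j)}(a)-\alpha^{(j-1)}(a)\|<1/i$ on $F_i$. Choose isometries $v_i^{(j)}$ with orthogonal ranges such that
\[
\|v_i^{(j)}\alpha^{(j)}(a)-av_i^{(j)}\|<\frac1{iN}\qquad(a\in F_i).
\]
Write $v_i=v_i^{(N)}$. The following sequences define elements of $\mathcal F$:
\[
v_i^{(0)},\qquad p=v_iv_i^*,\qquad e=\sum_{j=0}^Nv_i^{(j)}v_i^{(j)*},\qquad w=\sum_{j=1}^Nv_i^{(j-1)}v_i^{(j)*}.
\]
Here $ww^*=e-p$ and $w^*w=e-v^{(0)}v^{(0)*}$, so $[p]=[1]$ in $K_0(\mathcal F)$. Applying the first paragraph to $\alpha^{-1}$ gives isometries $v'_i$ with $v'_ia-\alpha(a)v'_i\to0$. Then $(v_iv'_i)$ is an isometry in $\mathcal F$ with range under $p$. Hence $p$ and $1$ are both full and properly infinite, and they are equivalent by Cuntz's theorem \cite{Cun}.

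Choose contractions $y_i$ representing an element $y\in\mathcal F$ with $y^*y=p$ and $yy^*=1$, and put $x_i=y_iv_i$. Then $x_i\alpha(a)-ax_i\to0$ for $a\in A_X$, while $x_i^*x_i$ and $x_ix_i^*$ tend strictly to $1$. Since $A$ is stable, there are isometries $T_i,T'_i\in\MM(A)$ with $T_iT_i^*+T'_iT_i'^*=1$ and $T_i\to1$ strictly. As in \cite{Gab20}, the dilations
\[
u_i=T_ix_iT_i^*+T_i(1-x_ix_i^*)^{1/2}T_i'^*+T'_i(1-x_i^*x_i)^{1/2}T_i^*-T'_ix_i^*T_i'^*
\]
are unitaries with $u_i\alpha(a)-au_i\to0$. Thus $\alpha=\lim\Ad u_i^*$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:main})]
Write $U=\UU(\MM(A))$, which is acyclic by Proposition \ref{prop:mult}. For (c), apply Proposition \ref{prop:intertwine} to $\Ad\colon U\to\Innbar(A)$. Its groups of central sequences are the groups $V^{\mathrm{abs}}$ of Variant \ref{var:abs}.

We prove (a) and (b) together. In case (a), put $G=\Innbar(A)$ and let $\Bbbk$ be any field. In case (b), put $\Bbbk=\FF_\ell$. In both cases $G$ satisfies $(*)$. Fix a simplex $X$ and consider the Polish group
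\[
\widetilde G=\{(\alpha,v)\in C(X,G)\times U:\ \alpha_0=\Ad v\}.
\]
It acts on $\UU(\MM(A_X))$ through $\alpha$, and
\[
\partial\colon\UU(\MM(A_X))\longrightarrow\widetilde G,\qquad u\longmapsto(\Ad u,u(0))
\]
is a Polish crossed module. Its image is dense. Indeed, for $(\alpha,v)\in\widetilde G$, condition $(*)$ gives unitaries $u_i$ with $\Ad u_i\to\Ad(v^*)\alpha$. Then $\Ad u_i(0)\to\id$, and so $\partial(vu_iu_i(0)^*)\to(\alpha,v)$.

A central sequence for this crossed module is a sequence with $\Ad u_i\to\id$ and $u_i(0)\to1$. After multiplication by the null sequence $u_i(0)^*$, it satisfies \eqref{eq:V}. The groups of central sequences are therefore the groups $V$ of Proposition \ref{prop:V}, and they are $\Bbbk$-acyclic. The group $\UU(\MM(A_X))$ is acyclic by Proposition \ref{prop:mult}. Proposition \ref{prop:intertwine} shows that $\widetilde G$ is $\Bbbk$-acyclic.

Let $H$ be the identity path component of $G$. It contains $\Inn(A)$, because $U$ is path connected \cite{CH}. Form the group
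\[
L=\{(\alpha,v,\beta)\in C(X,H)\times(U\rtimes H):\ \alpha_0=\Ad(v)\beta\}.
\]
The projection $L\to H$ onto $\beta$ has kernel $\widetilde G$, so its section $\beta\mapsto(\beta,1,\beta)$ is a homology isomorphism. The projection $L\to C(X,H)$ is surjective with kernel isomorphic to $U$, so it is a homology isomorphism as well. The composite of these two maps is the inclusion of constants $H\to C(X,H)$. Lemma \ref{lem:simplicial} now finishes the proof.
\end{proof}

\section{Examples}\label{sec:ex}
\begin{example}[Nuclear algebras]\label{ex:nuclear}
Let $A$ be separable, nuclear, stable and $\OO_\infty$-stable, and let $G$ be the group of automorphisms which map every closed ideal onto itself. By Kirchberg's classification \cite{Kir00,Gab24}, an element of $G$ whose class in ideal-related $KK$-theory is that of the identity is approximately inner. This applies to every element of the identity path component of $G$. Hence $G$ and its subgroup $\Innbar(A)$ have the same identity path component, and Theorem \ref{thm:main}(a) shows that
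\[
BG^\delta\longrightarrow BG
\]
is acyclic, whatever the ideal lattice of $A$.

Suppose in addition that every closed ideal is generated by projections, as happens when $A$ has real rank zero. Homotopic projections generate the same ideal, so a path of automorphisms starting at the identity stays in $G$. In this case $B\Aut(A)^\delta\to B\Aut(A)$ is itself acyclic.
\end{example}

\begin{example}[Homeomorphisms of the spectrum]\label{ex:prim}
Let $A$ be separable, nuclear, stable and $\OO_2$-stable. The $\OO_2$-stable classification theorem \cite{Kir00,Gab20} gives an exact sequence
\[
1\longrightarrow\Innbar(A)\longrightarrow\Aut(A)\longrightarrow\Homeo(\Prim A)\longrightarrow1 .
\]
The kernel is acyclic by Theorem \ref{thm:main}(c). Therefore $\Aut(A)\to\Homeo(\Prim A)$ is an isomorphism on the homology of discrete groups, with coefficients in any $\Homeo(\Prim A)$-module. In particular the two groups have the same abelianization. If $\Prim A$ is a closed manifold $M$, Thurston's theorem identifies the homology of the discrete group $\Aut(A)$ with that of the topological classifying space $B\Homeo(M)$.
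\end{example}

\begin{example}[Strongly self-absorbing algebras]\label{ex:ssa}
Let $D$ be strongly self-absorbing. Then $D$ is $\ZZ$-stable \cite{Win}, and $\Aut(D\otimes\KK)$ satisfies $(*)$. To see this, let $\alpha$ be a continuous family over $X$ with $\alpha_0=\id$. The projections $\alpha(1\otimes e_{11})$ and $1\otimes e_{11}$ of $C(X)\otimes D\otimes\KK$ are homotopic. After composing with an inner automorphism, we may therefore assume that $\alpha=\beta\otimes\id_{\KK}$ for a $C(X)$-linear automorphism $\beta$ of $C(X)\otimes D$. Any two unital homomorphisms $D\to C(X)\otimes D$ are approximately unitarily equivalent \cite[Corollary 1.12]{TW}, so $\beta$ is approximately inner.

Theorem \ref{thm:main}(b) now gives
\[
H^*\big(B\Aut(D\otimes\KK);\FF_\ell\big)\cong H^*\big(B\Aut(D\otimes\KK)^\delta;\FF_\ell\big)
\]
for all primes $\ell$. The space on the left is the infinite loop space studied in \cite{DP}. For the Jiang--Su algebra it is $BBU_\otimes$. Thus the discrete group $\Aut(\ZZ\otimes\KK)$ has the mod $\ell$ cohomology of $BBU_\otimes$.
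\end{example}

\begin{example}[AF algebras]\label{ex:af}
For an AF algebra $A$, the group $\Aut(A)$ satisfies $(*)$. Indeed, a continuous family of embeddings of a finite-dimensional algebra into $A$, parametrized by a simplex, is obtained from a single embedding by conjugation with a continuous family of unitaries. Hence $B\Aut(A)^\delta\to B\Aut(A)$ is a homology isomorphism with finite coefficients for every stable, $\ZZ$-stable AF algebra. By \cite{JS}, this includes every stable simple AF algebra other than $\KK$.
\end{example}

\begin{example}[The obstruction class]
Let $A$ be separable and stable, and let $C=C(\Prim A,\TT)$ be the discrete group of central unitary multipliers. The group $\Innbar(A)$ acts trivially on $C$. Put $Q=\Innbar(A)/\Inn(A)$. The exact sequence
\[
1\longrightarrow C\longrightarrow\UU(\MM(A))\longrightarrow\Innbar(A)\longrightarrow Q\longrightarrow1
\]
defines the usual obstruction class $BQ\to K(C,3)$. Its homotopy fibre is the classifying space of the discrete crossed module in the middle. This space is the base of a fibration with total space $B\Innbar(A)^\delta$ and fibre $B\UU(\MM(A))^\delta$. By Proposition \ref{prop:mult} and Theorem \ref{thm:main}(c), the obstruction class is an acyclic map if $A$ is $\OO_2$-stable, and a mod $\ell$ homology isomorphism if $A$ is $M_{\ell^\infty}$-stable. For instance, $\Out(M_{\ell^\infty})$ has the mod $\ell$ homology of $K(\TT^\delta,3)$.
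\end{example}

\end{document}
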